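\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathbb{F}}

\begin{document}

\title{Vertex-primitive digraphs have bounded arc-transitivity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Gamma$ be a finite digraph other than a directed cycle, and let $G$ be a group of automorphisms of $\Gamma$ which is primitive on vertices and transitive on $s$-arcs. We show that $s$ is bounded by an absolute constant. This answers a question of Giudici and Xia.
\end{abstract}

\section{Background and statement of the theorem}

A {\it digraph} $\Gamma$ is a finite set of vertices together with a non-empty relation $\to$ which is irreflexive and antisymmetric. An {\it $s$-arc} is a sequence of vertices $v_0\to v_1\to\dots\to v_s$. A group $G$ of automorphisms of $\Gamma$ is {\it $s$-arc-transitive} if it is transitive on $s$-arcs, and {\it vertex-primitive} if it is primitive on vertices.

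Suppose that $G$ is vertex-primitive. Then $\Gamma$ is connected, and every vertex has the same number $d$ of out-neighbours and of in-neighbours. We call $d$ the {\it valency}; it equals $1$ exactly when $\Gamma$ is a directed cycle. If $G$ is $s$-arc-transitive then it is $i$-arc-transitive for all $i\leq s$.

For finite undirected graphs of valency at least $3$, Weiss \cite{weiss} proved that $s\leq 7$. Praeger \cite{praeger} showed that there is no such bound for digraphs. Vertex-primitive examples are scarce, however. Apart from directed cycles, the first with $s=2$ were found by Giudici, Li and Xia \cite{glx1}, and none with $s=3$ is known. Giudici and Xia \cite[Question 1.1]{gx} asked whether there is an upper bound on $s$ for vertex-primitive $s$-arc-transitive digraphs that are not directed cycles, and they reduced this question to almost simple groups.

The question has since been studied one family at a time. The bound $s\leq2$ has been proved for linear groups \cite{glx2}, alternating groups \cite{pwy,alt}, Suzuki and Ree groups \cite{cgp1}, symplectic groups \cite{cgp2} and several further families of exceptional groups \cite{yc}. To our knowledge the question itself has remained open, with no bound known for the unitary or orthogonal groups. We answer it as follows:

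\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Suppose that $\Gamma$ is a digraph which is not a directed cycle, and that $G\leq \mathrm{Aut}(\Gamma)$ is vertex-primitive and $s$-arc-transitive. Then $s\leq C$.
\end{theorem}

The best possible value is expected to be $C=2$. We do not prove this, and we do not compute our constant.

Our treatment of the parabolic case draws on Gill's work on line-transitive linear spaces \cite{gill}. He considers certain subgroups $U_a$ of a Sylow subgroup $U$ of the point-stabilizer. Each of them fixes a second point, and each is {\it weakly closed}, that is, $U$ contains no other conjugate of it. Together these two properties pin down the line-stabilizer. In the other cases we set two similar properties against each other, with arcs in place of lines. A non-trivial weakly closed subgroup of a vertex-stabilizer cannot fix a neighbouring vertex. On the other hand, if $s$ is large then an arc-stabilizer has such small index, prime by prime, that it must contain such a subgroup. The groups $U_a$ themselves settle the parabolic case.

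Our use of factorizations of the vertex-stabilizer and of primitive prime divisors follows \cite{glx2}. The proof of Theorem \ref{main} depends on the classification of finite simple groups, and it takes up Sections \ref{reduction} to \ref{large}.

\section{A reduction to simple groups}\label{reduction}

Suppose that a vertex-primitive $s$-arc-transitive digraph exists with $s\geq3$ and $d\geq 2$. By \cite[Corollary 1.6]{gx} there is then one, for the same $s$, whose group is almost simple. So let $G$ have non-abelian simple socle $T$. The next lemma is \cite[Corollary 2.11]{gx}; we include the short proof.

\begin{lemma}\label{socle}
If $G$ is $s$-arc-transitive then $T$ is $(s-1)$-arc-transitive.
\end{lemma}
\begin{proof}
The group $T$ is transitive on $0$-arcs. Suppose that it is transitive on $i$-arcs, where $i+2\leq s$, and colour each $(i+1)$-arc by its $T$-orbit. Given an $(i+1)$-arc $(v_0,\dots,v_{i+1})$, choose $x\in T$ mapping $(v_0,\dots,v_i)$ to $(v_1,\dots,v_{i+1})$. The two $(i+1)$-arcs in the $(i+2)$-arc $(v_0,\dots,v_{i+1},v_{i+1}^x)$ have the same colour. As $G$ permutes the colours, the same holds for every $(i+2)$-arc. So all $(i+1)$-arcs which begin with $(v_1,\dots,v_{i+1})$ have one colour, and hence there is only one colour.
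\end{proof}

It is therefore enough to bound $s$ when $T$ itself is $s$-arc-transitive. In that case $2^s\leq d^s\leq|T|$, so we may ignore finitely many groups $T$. If $T=\Alt(n)$ with $n\geq7$ then $s\leq 2$ by \cite{alt}. We make the following suppositions until the end of Section \ref{large}:
\begin{itemize}
\item $T$ is a simple group of Lie type of characteristic $p$, of large order;
\item $T$ is $s$-arc-transitive, with $s\geq 2$.
\end{itemize}

\subsection{Notation}

For a prime $r$ we write $m_r$ for the $r$-part of an integer $m$. The last term of the derived series of a group $X$ is $X^{(\infty)}$. We say that a quasisimple group $L$ is {\it of type} $S$ if $L/Z(L)\cong S$.

Fix a vertex $v$ and put $H=T_v$. Choose $g\in T$ with $v\to v^g$, and put $v_i=v^{g^i}$. For $j\geq1$ let $H_j$ be the subgroup of $T$ fixing each of $v_0,\dots,v_j$, and let $H_{-j}$ be the subgroup fixing each of $v_{-j},\dots,v_0$. Then $H_{-j}^{g^j}=H_j$, and $s$-arc-transitivity gives
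\begin{equation}\label{basic}
|H:H_{\pm j}|=d^j \quad (j\leq s), \qquad\qquad H=H_{-j}H_j\quad (2j\leq s).
\end{equation}
In particular $d^s$ divides $|H|$. Also, if $N\unlhd H$ and $j\leq s$, then $|N:N\cap H_{\pm j}|$ divides $d^j$. Reversing all arcs interchanges $H_j$ and $H_{-j}$.

\subsection{Weak closure}

A subgroup $N\leq H$ is {\it weakly closed} if it is the only $T$-conjugate of $N$ contained in $H$. For example $H^{(\infty)}$ is weakly closed, because it contains every perfect subgroup of $H$. Part (i) of the next lemma is also a basic tool in \cite{glx2}.

\begin{lemma}\label{weak}
Let $1\neq N\unlhd H$.
\begin{itemize}
\item[(i)] The element $g$ does not normalize $N$.
\item[(ii)] If $N$ is weakly closed then $N\not\leq H_1$ and $N\not\leq H_{-1}$.
\item[(iii)] Suppose that $N$ is generated by quasisimple groups of type $S$, and that $H/N$ has no section isomorphic to $S$. Then $N$ is weakly closed.
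\end{itemize}
\end{lemma}
\begin{proof}
Since $\Gamma$ is connected and $T$ is transitive on arcs, $T=\langle H,g\rangle$. As $T$ is simple, this gives (i). If $N\leq H_{\pm1}$ then $N^{g^{\mp1}}\leq H$, so (ii) follows from (i). For (iii), a quasisimple subgroup of $H$ of type $S$ has trivial image in $H/N$.
\end{proof}

We now show that an abelian normal subgroup with few generators contributes little to $s$.

\begin{lemma}\label{abelian}
Let $Z$ be an abelian normal subgroup of $H$ generated by $n$ elements, and put $a=n(n+1)$. If $s\geq a$ then $d^{s-a}$ divides $|H:Z|^{a+1}$.
\end{lemma}
\begin{proof}
Put $e=d|H:Z|$ and fix a prime $r$. For $X\leq H$ and $j\geq1$, let $X(j)$ be generated by the $e^j$-th powers of the $r$-elements of $X$. This is an $r$-subgroup of $Z$. Let $X[j]$ be its largest elementary abelian subgroup.

Since $|Z:Z\cap H_{\pm1}|$ divides $d$, we have $h^e\in H_{\pm1}$ for all $h\in H$. Therefore
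$$H[j+1]\leq H_{\pm1}[j]\leq H[j].$$
Suppose that $H[j+1]=H[j]$. Then this normal subgroup of $H$ equals both $H_{-1}[j]$ and $H_{-1}[j]^g=H_1[j]$, so it is trivial by Lemma \ref{weak}(i). Thus the groups $H[j]$ decrease strictly until they become trivial. They have rank at most $n$, so $H(n+1)=1$.

This holds for every $r$, so the exponent of $Z$ divides $e^{n+1}$ and $|Z|$ divides $e^a$. Hence $d^s$ divides $d^a|H:Z|^{a+1}$.
\end{proof}

\section{The vertex-stabilizer is parabolic}\label{parabolic}

We use the standard properties of split $BN$-pairs, for which see \cite[Chapter 2]{carter}. Let $B$ be a Borel subgroup of $T$ and put $U=O_p(B)$. Let $W$ be the Weyl group, with simple reflections $\Pi$ and length function $\ell$, and let $n_w\in T$ represent $w\in W$. Put $q_w=|U:U\cap U^{n_w}|$. As in \cite{gill}, for $a\in\Pi$ we consider the proper subgroup
$$U_a=U\cap U^{n_a}$$
of $U$, which is obtained by leaving out one fundamental root subgroup.

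\begin{lemma}\label{notparabolic}
The group $H$ is not a parabolic subgroup of $T$.
\end{lemma}
\begin{proof}
Suppose that $H=P_J\geq B$, where $J\subset\Pi$. Put $D=N_{G_v}(B)$, so that $G_v=HD$ by the Frattini argument. The group $D$ permutes the $(B,B)$-double cosets in $T$, and so acts on $W$, preserving $\Pi$, $\ell$ and $J$. As $G_v$ is maximal in $G$, the group $D$ is transitive on $\Pi\setminus J$.

We have $\{x\in T: v\to v^x\}=Hn_wH$, where $w\neq1$ is the unique shortest element of its $(W_J,W_J)$-double coset. We may take $g=n_w$. Since $D$ fixes $v$ and preserves arcs, it normalizes $Hn_wH$ and so fixes $w$. Hence
$$\{a\in\Pi:\ell(aw)<\ell(w)\}\quad\text{and}\quad\{a\in\Pi:\ell(wa)<\ell(w)\}$$
are non-empty $D$-invariant subsets of $\Pi\setminus J$, and both must equal $\Pi\setminus J$. Choose $a\in\Pi\setminus J$. It follows that the two groups $X_{\pm}=U\cap U^{g^{\pm1}}$ both lie in $U_a$.

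The out-neighbours of $v$ fall into $U$-orbits of lengths $q_u$, where $u$ runs through the shortest representatives of the cosets $W_Ju\subseteq W_JwW_J$. Each such $u$ is $wy$ with $y\in W_J$ and $\ell(u)=\ell(w)+\ell(y)$, so $q_u=q_wq_y$. As $p$ divides $q_y$ for $y\neq1$, we obtain $d_p=q_w=|U:X_\pm|$. Thus $X_\pm$ is a Sylow $p$-subgroup of $H_{\pm1}$. Now $H=H_{-1}H_1$ gives
$$|U|=\frac{|H_{-1}|_p\,|H_1|_p}{|H_{-1}\cap H_1|_p}\leq\frac{|X_-||X_+|}{|X_-\cap X_+|}=|X_-X_+|\leq|U_a|,$$
which is a contradiction.
\end{proof}

If $O_p(H)\neq1$ then the maximality of $G_v$ gives $H=N_T(O_p(H))$. Then $H$ is parabolic by the Borel--Tits theorem \cite[\S3.1]{gls}. We conclude that $O_p(H)=1$.

\section{The rank is bounded}\label{small}

We need two standard facts. The first follows from the bounds of Landazuri and Seitz \cite{ls}: for simple groups $S$ of Lie type of bounded rank there is a constant $\delta>0$ such that
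\begin{equation}\label{index}
|S:X|\geq|S|^\delta\quad\text{for all proper subgroups } X<S.
\end{equation}
The second is the following.

\begin{lemma}\label{rank}
Let $X$ be a finite linear group of degree $n$, and let $r$ be a prime other than the characteristic. Then every elementary abelian $r$-section of $X$ has rank at most $2n$.
\end{lemma}
\begin{proof}
An $r$-subgroup of $X$ is monomial over the algebraic closure. So it has a diagonal normal subgroup, generated by $n$ elements, with quotient an $r$-subgroup of $\Sym(n)$. This quotient has order less than $r^n$.
\end{proof}

Note that $\Alt(t)$ has an elementary abelian $r$-subgroup of rank $\lfloor t/3\rfloor$ for $r=2$ and for $r=3$, provided $t\geq 4$.

\begin{lemma}\label{linear}
Suppose that $H$ embeds in $GL_n(\overline{\F}_p)$. Then $s$ is bounded in terms of $n$.
\end{lemma}
\begin{proof}
In this proof `bounded' means bounded in terms of $n$. Since $O_p(H)=1$, the theorem of Larsen and Pink \cite[Theorem 0.2]{lp} provides normal subgroups $Z\leq K$ of $H$ such that
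\begin{itemize}
\item $|H:K|$ is bounded;
\item $K/Z$ is a direct product of simple groups of Lie type;
\item $Z$ is an abelian $p'$-group.
\end{itemize}
The group $Z$ is diagonalizable, so it is generated by $n$ elements and $|H:C_H(Z)|\leq n!$. Replacing $K$ by $C_K(Z)$, we may assume that $K$ is a central product of $Z$ and of quasisimple groups.

Every non-abelian simple group has order divisible by $2$ and by one of $3$ and $5$. So the number of simple factors of $K/Z$ is bounded, by Lemma \ref{rank}. Their Lie ranks are bounded by the same lemma, since a group of large rank involves a large alternating group.

If $|H:Z|$ is bounded then we are done by Lemma \ref{abelian}. So we may assume that a factor $S$ of $K/Z$ of largest order satisfies $|S|>|H:K|$. Then Lemma \ref{abelian} gives bounded numbers $a$ and $b$ with
$$d^{s-a}\leq|S|^b.$$

Let $N$ be the product of the components of $K$ of type $S$. No non-abelian composition factor of $H/N$ is isomorphic to $S$ or larger than $S$. So $N$ is weakly closed by Lemma \ref{weak}(iii), and some component $L$ of $N$ does not lie in $H_1$. As $L$ is perfect, $L\cap H_1$ maps onto a proper subgroup of $S$, of index at most $d$. By (\ref{index}) we have $d\geq|S|^\delta$, and so $s\leq a+b/\delta$.
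\end{proof}

An exceptional group $T$ embeds in $GL_{248}(\overline{\F}_p)$, and a classical group of dimension $n$ embeds in $GL_{n^2}(\overline{\F}_p)$. So Theorem \ref{main} holds for exceptional groups and for classical groups of bounded dimension.

\section{The rank is large}\label{large}

From now on $T$ is a classical group whose natural module $V$ has dimension $n$, where $n$ exceeds a suitable absolute constant. Here (\ref{index}) fails, and we replace it by a statement about divisibility.

\begin{lemma}\label{divides}
There is an absolute constant $c$ with the following property. If $S$ is a simple classical group, $X\leq S$, and $|S:X|^c$ divides $|S|$, then $X=S$.
\end{lemma}
\begin{proof}
Suppose that $X<S$ and $c\geq3$. Then $|X|$ is divisible by every prime dividing $|S|$. Such subgroups were determined by Liebeck, Praeger and Saxl \cite[Corollary 5]{lps2}. Apart from finitely many groups $S$, the group $X$ normalizes a naturally embedded subgroup $X_0$, where $k$ is even and $(S,X_0)$ is one of
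\begin{gather*}
(PSp_{2k}(q),\Omega^-_{2k}(q)),\qquad (\Omega_{2k+1}(q),\Omega^-_{2k}(q)),\\
(P\Omega^+_{2k}(q),\Omega_{2k-1}(q)),\qquad (PSp_4(q),PSp_2(q^2)).
\end{gather*}
By taking $c$ large we exclude the finitely many exceptions and, using (\ref{index}), the last pair and all pairs with $k\leq6$.

If $k\geq8$, let $r$ be a primitive prime divisor of $q^k-1$, which exists by Zsigmondy's theorem. Put $\rho=(q^k-1)_r$. Then $|S|_r=\rho^2$ and $|N_S(X_0)|_r=\rho$. So $|S:X|^3$ does not divide $|S|$, a contradiction.
\end{proof}

We apply Aschbacher's theorem \cite{asch} in the form \cite[Theorem 1.2.1]{kl}. If $G_v$ belongs to the class $\mathcal S$ then it is almost simple. In that case $s\leq2$ by \cite[Corollary 3.4]{glx2}, which gives this bound for every connected digraph with an almost simple vertex-stabilizer.

Otherwise $H$ is a non-parabolic member of one of the geometric classes $\C_1,\dots,\C_8$. The structure of these groups is taken from \cite[Chapter 4]{kl}. We divide them into four kinds.

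\subsection{Normalizers of Singer subgroups}

Let $H\in\C_3$ be of type $GL_1$ or $GU_1$. Then $n$ is prime, and $H$ has a cyclic normal subgroup of index dividing $n$. By Lemma \ref{abelian}, $d^{s-2}$ divides $n^3$. So $s\leq5$.

\subsection{Normalizers of symplectic-type groups}

Let $H\in\C_6$, so that $n=r^m$ for a prime $r$. Put $P=H^{(\infty)}$. Then $|H:P|\leq2$, and $P$ has an elementary abelian minimal normal subgroup $E$ of order $r^{2m}$. The quotient $P/E$ is the quasisimple group $Sp_{2m}(r)$ or, when $r=2$, possibly $\Omega^\pm_{2m}(2)$. Let $S$ be its simple quotient. Then $|H|$ divides $|S|^4$.

Suppose that $s\geq8c$. The image of $P\cap H_2$ in $S$ has index dividing $d^2$, and $d^{8c}$ divides $|S|^4$. By Lemma \ref{divides} this image is $S$. Hence $(P\cap H_2)E=P$, and $d^2=|H:H_2|\leq2|E|$.

It follows that $(P\cap H_1)E=P$ and that $E\cap H_1$ is normal in $P$. But $P$ is weakly closed, so $P\not\leq H_1$. Therefore $E\cap H_1=1$ and $d\geq|E|$, which contradicts $d^2\leq 2|E|$. So $s<8c$.

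\subsection{Wreath products of soluble groups}

Let $H$, in $\C_2$ or $\C_7$, be of type $I\wr\Sym(t)$, where $I$ is a soluble classical group. Then $I$ has dimension at most $4$, so $t$ is large. The kernel $R$ of the action of $H$ on the $t$ factors is soluble, and $H/R$ is $\Alt(t)$ or $\Sym(t)$.

\begin{lemma}\label{top}
If $2j\leq s$ then $H_j$ and $H_{-j}$ both induce at least $\Alt(t)$ on the factors. In particular $d^j\leq2|R|$.
\end{lemma}
\begin{proof}
The induced groups $X$ and $Y$ factorize $H/R$, by (\ref{basic}). They have the same non-abelian composition factors, since $H_j\cong H_{-j}$ and $R$ is soluble. So if one of them contains $\Alt(t)$ then both do.

Suppose that neither does. By \cite[Theorem D]{lps1} we may assume that $Y$ is transitive and that $\Alt(t-i)\unlhd X$ for some $i\leq5$. Then $Y$ has $\Alt(t-i)$ as a composition factor, so $|\Sym(t):Y|\leq2t^5$. But a transitive subgroup not containing $\Alt(t)$ has index at least exponential in $t$. This is clear for imprimitive groups, and follows from Bochert's theorem \cite[Theorem 3.3B]{dm} for primitive ones.
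\end{proof}

One of the following holds:
\begin{itemize}
\item[(a)] $|R|\leq A^t$ for an absolute constant $A$;
\item[(b)] $H\in\C_2$, and $I$ is $GL_1(q)$, $GU_1(q)$ or $O_2^\pm(q)$. Its natural cyclic subgroup $Z$, of order $q\pm1$ and index at most $2$, satisfies $|Z|\geq256$.
\end{itemize}

Consider (a). The group $P=H^{(\infty)}$ is weakly closed, so $P\cap H_1$ lies in a maximal subgroup $Y$ of $P$. Since $H_1^{(\infty)}\leq Y$, Lemma \ref{top} gives $P=Y(R\cap P)$. So the primitive group induced by $P$ on the cosets of $Y$ has a non-trivial soluble normal subgroup. It is therefore affine, of degree $r^k$ say.

This group is perfect, so it has $\Alt(t)$ as a composition factor. Hence so does its point-stabilizer, which is a subgroup of $GL_k(r)$. By Lemma \ref{rank}, $2k\geq\lfloor t/3\rfloor$, and so $d\geq r^k\geq2^{t/8}$. As $d^{\lfloor s/2\rfloor}\leq2A^t$, we have an absolute bound on $s$.

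Now consider (b), and suppose that $s\geq10$. Here $H$ is the stabilizer in $T$ of a decomposition $V=V_1\oplus\dots\oplus V_t$. We replace $T$ and its subgroups by their preimages in the quasisimple classical group on $V$. Then $R\leq I^t$ and $|R|\geq|Z|^{t-1}$. By Lemma \ref{top}, $d^5\leq2|R|\leq|Z|^{2t}$, and so
\begin{equation}\label{smalld}
d<|Z|^{t/2}.
\end{equation}

By the same lemma $R_\pm=R\cap H_{\pm1}$ is the soluble radical of $H_{\pm1}$. Let $\Delta_\pm\leq Z^t$ be generated by the squares of the elements of $R_\pm$. Then $\Delta_-^g=\Delta_+$.

Fix a sign, and let $\Sigma_i$ be the set of characters of $\Delta_\pm$ on $V_i\otimes\overline{\F}_p$. This set has the form $\{\chi\}$ if $\dim V_i=1$, and $\{\chi,\chi^{-1}\}$ if $\dim V_i=2$. So any two of these sets are equal or disjoint. Since $H_{\pm1}$ permutes the $V_i$ primitively, the sets $\Sigma_i$ are all equal or pairwise disjoint.

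If they are all equal then $\Delta_\pm$ is faithful on $V_1$, so $|\Delta_\pm|\leq|Z|$. Then $|R_\pm\cap Z^t|\leq2^t|Z|$ and $|R_\pm|\leq4^t|Z|$. This gives
$$d\geq|R:R_\pm|\geq|Z|^{t-2}/4^t\geq|Z|^{t/2},$$
contrary to (\ref{smalld}).

So, for both signs, the sets $\Sigma_i$ are pairwise disjoint. The spaces $V_i\otimes\overline{\F}_p$ can then be recovered from $\Delta_\pm$. If $\dim V_i=1$ they are its weight spaces, and if $\dim V_i=2$ they are the sums of the weight spaces for $\chi$ and $\chi^{-1}$. Since $\Delta_-^g=\Delta_+$, the element $g$ preserves the decomposition. Thus $g\in H$, which is absurd. So $s\leq9$ in case (b).

\subsection{The remaining geometric subgroups}

In all other cases $H$ is built from one or two classical groups, or is of type $I\wr\Sym(t)$ with $I$ insoluble. Choose one of these classical groups, $I$ say, having a non-abelian composition factor $S$ of largest possible order. Let the natural module of $I$ have dimension $m$ over $\F_Q$. If a second classical group occurs then it is defined over the same field, and comparison of orders shows that it has dimension at most $2m$.

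Let $N$ be the product of the components of $H$ of type $S$. If $H$ is of type $I\wr\Sym(t)$ with $t\geq5$, let $M$ be the kernel of the action of $H$ on the $t$ factors. In every other case set $t=1$ and $M=H$. Then we have:
\begin{itemize}
\item $1\neq N\leq M$, and $M/N$ has no section isomorphic to $S$;
\item if $t\geq5$ then the components of $N$ fall into $t$ blocks, on which $H$ induces $H/M$, and this group is $\Alt(t)$ or $\Sym(t)$;
\item $|H|$ divides $b\cdot t!\cdot|GL_{2m}(Q)|^{5t}$, where $b$ is $1$ or a prime.
\end{itemize}
The factor $b$ allows for the degree of the field extension in $\C_3$.

\begin{lemma}\label{order}
If the prime $r$ divides $|S|$ then $|H|_r\leq|S|_r^{500t}$.
\end{lemma}
\begin{proof}
Since $b_r\leq r$ and $(t!)_r\leq r^t$, it is enough to show that $|GL_{2m}(Q)|_r\leq|S|_r^{96}$. Put $q=\sqrt Q$ if $I$ is unitary, and $q=Q$ otherwise. If $r=p$ then $|GL_{2m}(Q)|_p\leq q^{4m^2}$ and $|S|_p\geq q^{m^2/16}$, as required.

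Let $r\neq p$. Let $e$ be the order of $q$ modulo $r$, and put $\rho=(q^{2e}-1)_r$. We have $(q^{ej}-1)_r\leq\rho j_r$ for all $j\geq1$. So, with $k=\lfloor4m/e\rfloor$,
$$|GL_{2m}(Q)|_r\leq|GL_{4m}(q)|_r\leq\rho^k(k!)_r\leq\rho^{8m/e}.$$

By the order formulae there is a divisor $z$ of $|S|$ such that $z|S|$ is a power of $q$ times a product of terms $q^i\pm1$. These terms include $q^{2i}-1$ for $i=1$ and for all $i\leq m/2-1$. As $r$ divides $|S|$, at least one term is divisible by $\rho$. Hence $z|S|$ is divisible by $\rho^l$, where $l=\max\{1,\lfloor(m/2-1)/e\rfloor\}$. Since $m/e\leq6l$, we obtain
$$|GL_{2m}(Q)|_r\leq\rho^{48l}\leq|S|_r^{96}.\qedhere$$
\end{proof}

\begin{lemma}\label{base}
The group $N$ is weakly closed.
\end{lemma}
\begin{proof}
If $t=1$ this is Lemma \ref{weak}(iii), so let $t\geq5$. Let $N$ have $k$ components, and let $N'\leq H$ be a $T$-conjugate of $N$. Let $J$ be the product of those components of $N'$ which do not lie in $M$, and suppose that there are $j\geq1$ of them. The other $k-j$ components lie in $N$, and $J$ centralizes them. So the centralizer of $J$ in $N/Z(N)\cong S^k$ has order at least $|S|^{k-j}$.

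Suppose that $J$ moves $\mu$ of the components of $N$. The permutation group which it induces on them has order divisible by $|S|^j$, and hence by $4^j$. So $\mu>2j$. As $J$ is perfect, its non-trivial orbits have length at least $5$. Thus it has at most $k-4\mu/5<k-j$ orbits on the components of $N$.

An element of $N/Z(N)$ centralized by $J$ is determined by one coordinate from each orbit. So the centralizer has order less than $|S|^{k-j}$, a contradiction. Therefore $j=0$ and $N'=N$.
\end{proof}

If $t\geq5$ then one of $H_1$ and $H_{-1}$ is transitive on the $t$ blocks. Otherwise $H_{-1}$ and $H_1$ would fix non-empty proper sets of blocks, $\Lambda$ and $\Lambda'$ say. Then $|\Lambda^h\cap\Lambda'|$ would be the same for all $h\in H=H_{-1}H_1$, which is false for a group inducing $\Alt(t)$. After reversing arcs if necessary, we may assume that every orbit of $H_1$ on the components of $N$ has length at least $t$. This is trivially true if $t=1$.

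Write $\overline N=N/Z(N)=S_1\times\dots\times S_k$, and let $L$ be the image of $N\cap H_1$ in $\overline N$. Then $H_1$ normalizes $L$, and $|\overline N:L|$ divides $d$. By Lemma \ref{order},
\begin{equation}\label{final}
|\overline N:L|_r^{\,s}\leq|S|_r^{500t}\quad\text{for every prime $r$ dividing $|S|$.}
\end{equation}

Suppose that $s>\max\{500c,1000\}$. Let $X_i$ be the projection of $L$ to $S_i$. At least $t$ of these projections have the same order as $X_i$, so $|S_i:X_i|^t$ divides $|\overline N:L|$. By (\ref{final}), $|S_i:X_i|^c$ divides $|S|$. So $X_i=S_i$ for all $i$, by Lemma \ref{divides}.

By Scott's lemma \cite[p.~328]{scott}, $L$ is now a direct product of full diagonal subgroups, one for each part of a partition of $\{S_1,\dots,S_k\}$. This partition is invariant under $H_1$. If some part has more than one member, then at least $t$ of the $S_i$ lie in such parts. In that case $|\overline N:L|$ is a power of $|S|$ with exponent at least $t/2$, contrary to (\ref{final}).

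So $L=\overline N$. As $N$ is perfect, $N\leq H_1$. This contradicts Lemmas \ref{weak}(ii) and \ref{base}. Hence $s\leq\max\{500c,1000\}$, and Theorem \ref{main} is proved.

\section{Concluding remarks}

The bound carries over to the bipartite situation:

\begin{corollary}
Let $\Gamma$ be a bipartite digraph of valency $d\geq2$. Let $G\leq\mathrm{Aut}(\Gamma)$ preserve the bipartition and be vertex-transitive and $s$-arc-transitive. If the stabilizer of a part is primitive on that part then $s\leq2C+1$.
\end{corollary}
\begin{proof}
We may assume that $s\geq4$. On the given part write $u\Rightarrow w$ if there is a $2$-arc from $u$ to $w$. If $u\Rightarrow w\Rightarrow u$ then some $4$-arc is closed. Hence all $4$-arcs are closed, which forces $d=1$. So $\Rightarrow$ defines a digraph of valency at least $2$, with a vertex-primitive $\lfloor s/2\rfloor$-arc-transitive group. Now apply Theorem \ref{main}.
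\end{proof}

When $G$ has socle of Lie type and the vertex-stabilizer is parabolic, Lemmas \ref{socle} and \ref{notparabolic} give the expected bound $s\leq2$. For the families treated in \cite{glx2,cgp1,cgp2,yc} that bound was already known for all stabilizers. Our argument does not decide whether it holds in general.

\end{document}
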